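\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfb}{\mathsf b}

\begin{document}
\title[Global deformation with DEC]{Global deformation for initial data sets with the dominant energy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study deformations of arbitrary size that preserve the dominant energy condition on a closed manifold. In every dimension $n\ge3$, the space of initial data sets with the strict dominant energy condition is shown to be homotopy equivalent to a purely Riemannian space, that of the pairs $(g,h)$ for which $-4\Delta+R_g+h^2-2|dh|$ is a positive operator. The proof uses an explicit nonlinear deformation built from an equation of Jang type and a linear Fokker--Planck equation. In dimension four, the deformation classes detect the smooth structure: a nonzero Seiberg--Witten invariant gives rise to an integer that is conserved under deformation and that separates expanding from contracting data. On a symplectic four-manifold, expanding data can be deformed to contracting data if and only if the manifold is rational or ruled.
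\end{abstract}
\maketitle

\section{Introduction}

Much of the geometry of the dominant energy condition $\mu\ge|J|_g$ has been found by moving an initial data set without losing the inequality. The deformations used for this purpose are small. Perturbations with noncompact support make the inequality strict in the proofs of the positive mass theorem \cite{SY,EHLS}. J.~Corvino and L.-H.~Huang \cite{CH} achieved the same with compact support, under a no-kernel condition, by modifying the constraint operator so as to cancel the first order dependence of $|J|_g$ on the metric. The present paper concerns deformations of arbitrary size. We ask which initial data sets can be joined to one another with the energy condition in force along the way, and more generally what the space of all such data looks like. The Cauchy surfaces of a spacetime form a connected family, so an invariant of such deformations is conserved by the Einstein equations for any matter that obeys the energy condition.

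Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, and
\[
\cD(M)=\{(g,K):\mu>|J|_g\}
\]
carries the $C^\infty$ topology. The time-symmetric data in $\cD(M)$ are the metrics of positive scalar curvature. Their topology has a large literature, including the theorems of F.~Marques \cite{Ma} and of R.~Bamler and B.~Kleiner \cite{BK} in dimension three. The study of $\cD(M)$ itself was begun by J.~Gl\"ockle \cite{G1,G2}. He used the Dirac--Witten operator to find nontrivial homotopy groups, and to show on many spin manifolds that big bang data ($\tr_gK>0$) cannot be deformed to big crunch data ($\tr_gK<0$). B.~Ammann and Gl\"ockle \cite{AG} treated the weak inequality, and R.~Gicquaud and Gl\"ockle \cite{GG} the vacuum constraints. These works exhibit particular classes, all represented by data of constant mean curvature, and do not describe the homotopy type. In \cite{GG} it is asked whether constant mean curvature data account for all of the topology, and dimension four is listed as open.

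There is a basic difficulty in reducing these questions to scalar curvature. R.~Schoen and S.-T.~Yau \cite{SY} use Jang's equation to pass from $(g,K)$ to a Riemannian metric. This gives an endpoint but no path. Their identity controls one component of the energy-momentum vector, up to a divergence, whereas along a path the whole vector has to stay timelike at every point. Moreover, the solutions of Jang's equation may blow up.

We construct such a path. To describe where it ends, let
\[
S(g,\phi)=R_g+2\Delta_g\phi-|d\phi|_g^2
\]
be the weighted scalar curvature of G.~Perelman \cite{P}, and let $\cB(M)$ be the space of triples of a metric and two functions
\[
\cB(M)=\{(g,h,\phi):S(g,\phi)+h^2-2|dh|_g>0\}.
\]
This is the inequality that underlies M.~Gromov's $\mu$-bubble method \cite{Gr}. The admissible $\phi$ form a convex set, so $\cB(M)$ is homotopy equivalent to the space of pairs $(g,h)$ for which $-4\Delta+R_g+h^2-2|dh|$ is positive. To any triple we assign the umbilic initial data set
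\[
\iota(g,h,\phi)=\Big(e^{-\frac{2\phi}{n-1}}g,\ \tfrac{h}{n-1}\,e^{-\frac{\phi}{n-1}}g\Big).
\]

\begin{theorem}\label{thm:main}
For every closed connected manifold $M$ of dimension $n\ge3$, the map $\iota$ is a homotopy equivalence from $\cB(M)$ to $\cD(M)$.
\end{theorem}

In particular, every family of initial data sets in $\cD(M)$ can be deformed to a family in which $K$ is a function times $g$. The homotopy type is unchanged if $\cD(M)$ is enlarged to the space $\cD'(M)$ that also contains the data with $\mu\ge|J|_g$ satisfying the no-kernel condition of \cite{CH} (Proposition~\ref{prop:kernel}). This space contains all vacuum data with cosmological constant $\Lambda>0$, and those with $\Lambda=0$ that have no Killing initial data.

The proof attaches to each initial data set a metric in which the expanding and the contracting regions are separated by a long band of positive scalar curvature, in the spectral sense. In dimension four this brings in gauge theory. We show that the number of positive classes of the intersection form that lie on the expanding side is an invariant.

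\begin{theorem}\label{thm:SW}
Let $M$ be a closed connected oriented four-manifold. Suppose that either
\begin{enumerate}
\item[(i)] $b^+(M)\ge2$, and some Seiberg--Witten or Bauer--Furuta invariant of $M$ is nonzero, or
\item[(ii)] $M$ is symplectic, and is not rational or ruled.
\end{enumerate}
Then there is a locally constant function $\sfb:\cD'(M)\to\{0,1,\dots,b^+(M)\}$ such that $\sfb=b^+(M)$ if $\tr_gK\ge0$ everywhere, and $\sfb=0$ if $\tr_gK\le0$ everywhere.
\end{theorem}

Rational and ruled surfaces, by which we mean $\mathbb{CP}^2$, the $S^2$-bundles over surfaces, and their blow-ups, carry metrics $g$ of positive scalar curvature. The path $(g,tg)$ then joins contracting to expanding data. This gives a complete answer for symplectic manifolds, which extends to initial data sets the theorem of A.~Liu \cite{Liu} and H.~Ohta and K.~Ono \cite{OO} on positive scalar curvature.

\begin{corollary}\label{cor:symp}
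On a closed symplectic four-manifold, $\cD(M)$ contains a path from $\{\tr_gK>0\}$ to $\{\tr_gK<0\}$ if and only if $M$ is rational or ruled.
\end{corollary}

\begin{remark}
Such a path exists on $\mathbb{CP}^2\#8\overline{\mathbb{CP}}{}^2$ and does not exist on the Barlow surface, which is homeomorphic to it. These manifolds are simply connected and not spin, so the obstructions of \cite{G1,G2,AG} do not apply. Nor can Theorem~\ref{thm:SW} be reduced to an obstruction on $M\times S^1$, because that product has positive scalar curvature when $M$ is, for example, a quintic surface \cite[Remark 1.25]{Ro}. We do not decide whether a path as in Corollary~\ref{cor:symp} forces positive scalar curvature on an arbitrary four-manifold.
\end{remark}

It follows, for instance, that a five-dimensional vacuum spacetime with $\Lambda>0$ whose Cauchy surface is as in Theorem~\ref{thm:SW} cannot bounce from contraction to expansion. Intermediate values of $\sfb$ also occur.

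\begin{theorem}\label{thm:vacuum}
Let $X_1,X_2$ be closed simply connected symplectic four-manifolds with $b^+(X_i)\equiv3\pmod 4$, and let $\Lambda\ge0$. Then $M=X_1\#X_2$ carries vacuum initial data with cosmological constant $\Lambda$ that lie in $\cD'(M)$ and have $\sfb=b^+(X_1)$. No Cauchy surface in the development of these data, or of any nearby vacuum data, has mean curvature everywhere $\ge0$ or everywhere $\le0$.
\end{theorem}

Thus a whole component of $\cD'(M)$ contains no data of constant mean curvature, and the question in \cite{GG} has a negative answer for these simply connected manifolds. Spacetimes without such Cauchy surfaces were found by R.~Bartnik \cite{Ba}, by P.~Chru\'sciel, J.~Isenberg and D.~Pollack \cite{CIP}, and by E.~Ling and A.~Ohanyan \cite{LO}, on three-manifolds with large fundamental group.

Section~\ref{sec:prelim} fixes notation and introduces the graph equations. Section~\ref{sec:global} derives Theorem~\ref{thm:main} from a deformation result, Theorem~\ref{thm:path}. Section~\ref{sec:four} treats dimension four. Theorem~\ref{thm:path} is proved in Section~\ref{sec:path}. The appendices contain an existence proof and an algebraic inequality.

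\section{Preliminaries}\label{sec:prelim}

All manifolds and tensors are smooth. We set $\kappa=\frac{n-2}{n-1}\in[\frac12,1)$.

\subsection{Initial data sets}
The momentum tensor of $(g,K)$ is $\pi^{ij}=K^{ij}-(\tr_gK)g^{ij}$, and
\[
2\mu=R_g-|\pi|_g^2+\tfrac1{n-1}(\tr_g\pi)^2,\qquad J=\Div_g\pi .
\]
For a hypersurface with future unit normal $\mathbf n$ in a spacetime with Einstein tensor $\mathbf G$, we take $K$ to be the tangential part of $\nabla\mathbf n$. Then $\mathbf G(\mathbf n,N\mathbf n+X)=\mu N+J(X)$.

\begin{lemma}\label{lem:conf}
For a triple $(g,h,\phi)$ and $s\in[0,1]$, let $\omega=-s\phi/(n-1)$ and $(g_s,h_s,\phi_s)=(e^{2\omega}g,e^{-\omega}h,(1-s)\phi)$. Then
\begin{equation}\label{eq:conf}
e^{2\omega}\big(S(g_s,\phi_s)+h_s^2-2|dh_s|_{g_s}\big)\ge S(g,\phi)+\kappa h^2-2|dh|_g .
\end{equation}
The map $\iota$ sends $\cB(M)$ into $\cD(M)$. For fixed $(g,h)$, the set of $\phi$ with $\iota(g,h,\phi)\in\cD(M)$ is convex.
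\end{lemma}
\begin{proof}
The conformal transformation laws give
\[
e^{2\omega}S(g_s,\phi_s)=S(g,\phi)+\tfrac{s(2-s)}{n-1}|d\phi|^2,\qquad
e^{2\omega}|dh_s|_{g_s}=\big|dh+\tfrac{s}{n-1}h\,d\phi\big|.
\]
Now $2s|h||d\phi|\le s^2|d\phi|^2+h^2$ implies \eqref{eq:conf}. The data set $\iota(g,h,\phi)=(g_1,\frac{h_1}{n-1}g_1)$ has $2\mu=R_{g_1}+\frac n{n-1}h_1^2$ and $J=-dh_1$. Hence
\[
2e^{2\omega}(\mu-|J|)=R_g+2\Delta\phi-\kappa|d\phi|^2+\tfrac n{n-1}h^2-2\big|dh+\tfrac1{n-1}h\,d\phi\big|
\]
with $s=1$. This is concave in $\phi$, and by \eqref{eq:conf} it is at least $S(g,\phi)+h^2-2|dh|$.
\end{proof}

Several constructions below involve a choice from a nonempty convex set, where each choice stays admissible for nearby data. Our spaces are metrizable, so a partition of unity makes such a choice continuous, and any two continuous choices are homotopic. This applies to conditions of the form $A\ge A_0$, $A\epsilon\le\epsilon_0$, which are convex in $(A,A\epsilon)$.

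\subsection{The no-kernel condition}
Let $\Phi(g,\pi)=(2\mu,J)$. The modified linearized operator of \cite{CH} is
\[
D\Phi^0(\dot g,\dot\pi)=D\Phi(\dot g,\dot\pi)+\big(0,\tfrac12\dot g\cdot J\big),\qquad(\dot g\cdot J)^i=g^{ij}\dot g_{jk}J^k.
\]
Let $\cD'(M)$ be the union of $\cD(M)$ and the set of data with $\mu\ge|J|_g$ for which $(D\Phi^0)^*$ has trivial kernel.

\begin{proposition}\label{prop:kernel}
The inclusion $\cD(M)\subset\cD'(M)$ is a homotopy equivalence.
\end{proposition}
\begin{proof}
If $D\Phi^0(\dot g,\dot\pi)=(2\psi,Y)$, then moving by $t(\dot g,\dot\pi)$ increases $\mu-|J|$ by at least $t(\psi-|Y|)-O(t^2)$. This is because $|J-\frac t2\dot g\cdot J|_{g+t\dot g}\le|J|_g$ for small $t$ \cite[Lemma 3.3]{CH}. The operator $D\Phi^0(D\Phi^0)^*$ is elliptic \cite[Section 5.2]{CH}, so $D\Phi^0$ is onto where the no-kernel condition holds. Near such a point we can therefore use a fixed direction with $\psi-|Y|>\frac12$. Near a point of $\cD(M)$ we use the zero direction. A partition of unity gives a continuous direction $\dot z$ and a continuous $t_0>0$ with $z+t\dot z\in\cD(M)$ for $z\in\cD'(M)$ and $0<t\le t_0(z)$. This deforms $\cD'(M)$ into $\cD(M)$ and preserves $\cD(M)$.
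\end{proof}

\subsection{Graphs}\label{sub:graphs}
For a function $f$ on $(M,g)$, let $\gamma=g+df^2$ be the metric of its graph in $M\times\R$. We write
\[
W=\sqrt{1+|df|_g^2},\qquad\Theta=W^{-1},\qquad V=\Theta\nabla^gf,\qquad v=\nabla^\gamma f=\Theta V,\qquad\beta=|v|_\gamma=|V|_g .
\]
Thus $\beta^2+\Theta^2=1$, the upward unit normal is $\nu=(-V,\Theta)$, and
\begin{equation}\label{eq:split}
|dh|_g^2=|dh|_\gamma^2+V(h)^2
\end{equation}
for every function $h$. Let $H_\phi(f)=\Div_gV-V(\phi)$ and $H=H_0$. Note that $\Delta_\gamma f=\Theta H$. The following is the weighted form of the stability identity for graphs, cf.~\cite{SY,Gr}. Here $\mathrm{II}$ is the second fundamental form of the graph.

\begin{lemma}\label{lem:stab}
$S(\gamma,\phi+\log W)=S(g,\phi)+H_\phi^2+|\mathrm{II}|^2+|d\log W|_\gamma^2+2V(H_\phi)$.
\end{lemma}
\begin{proof}
Put $\Ric_\phi=\Ric+\nabla^2\phi$ on $M\times\R$ and $\Delta_\phi=\Delta_\gamma-\nabla^\gamma\phi\cdot\nabla^\gamma$. Vertical translations preserve the metric and the weight, so the variation formula for weighted mean curvature gives
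\begin{equation}\label{eq:jacobi}
\Delta_\phi\Theta+\big(|\mathrm{II}|^2+\Ric_\phi(\nu,\nu)\big)\Theta=-v(H_\phi).
\end{equation}
The Gauss equation reads $S(g,\phi)=S(\gamma,\phi)+2\Ric_\phi(\nu,\nu)+|\mathrm{II}|^2-H_\phi^2$. Combine these with $S(\gamma,\phi-\log\Theta)=S(\gamma,\phi)-2\Theta^{-1}\Delta_\phi\Theta+|d\log\Theta|_\gamma^2$.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $\mathcal K(x,\nu)$ be a smooth function of $x\in M$ and of a unit vector $\nu\in T_xM\times\R$. Let $c_1,c_2\ge0$ be constants with $c_1+c_2>0$. Then
\[
H(f)=\mathcal K(x,\nu)+(c_1+c_2\Theta)f
\]
has a unique solution. It depends continuously on $(g,\mathcal K,c_1,c_2)$, and $(c_1+c_2)|f|\le\max_x|\mathcal K(x,\partial_z)|$.
\end{proposition}

The proof is in Appendix~\ref{app:exist}. Equations that involve $H_\phi$ are included, since $V(\phi)$ is a function of $(x,\nu)$.

\begin{definition}\label{def:jang}
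For an initial data set $(g,K)$ and $\epsilon>0$, the \emph{Jang graph} is the graph of the solution of
\begin{equation}\label{eq:jang}
H(f)=\tr_\gamma K+2\epsilon\Theta f .
\end{equation}
We set $\eta=-\epsilon f$.
\end{definition}

This differs from the regularization in \cite{SY} by the factor $\Theta$, which is what makes the algebra in Section~\ref{sec:path} close. The function $\eta$ plays the role of an expansion rate. The maximum principle gives
\begin{equation}\label{eq:bounds}
\min\tr_gK\le2\eta\le\max\tr_gK,\qquad|d\eta|_\gamma\le\epsilon,\qquad|\Delta_\gamma f|\le|H|\le C_0:=2n\max|K|_g .
\end{equation}
Replacing $K$ by $-K$ changes the signs of $f$ and $\eta$.

\section{Global deformation with the dominant energy condition}\label{sec:global}

For $(g,K)\in\cD(M)$, let $\delta=\min(\mu-|J|_g)$. The next two results are proved in Section~\ref{sec:path}.

\begin{proposition}\label{prop:spectral}
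Let $C_1=4+C_0^2/\delta$. For every $\epsilon>0$ and every function $\psi$, the Jang graph satisfies
\[
\int_M\big(4|d\psi|_\gamma^2+(R_\gamma+C_1\eta^2)\psi^2\big)\,dV_\gamma\ge\delta\int_M\psi^2\,dV_\gamma .
\]
\end{proposition}

\begin{theorem}\label{thm:path}
There are $A_0,\epsilon_0>0$, depending locally uniformly on $(g,K)\in\cD(M)$, with the following property. If $A\ge A_0$ and $A\epsilon\le\epsilon_0$, then there is a path in $\cD(M)$ from $(g,K)$ to $\iota(\gamma,A\eta,\phi_*)$ for some function $\phi_*$. The path and $\phi_*$ depend continuously on $(g,K,A,\epsilon)$.
\end{theorem}

Theorem~\ref{thm:path} will give a right homotopy inverse of $\iota$. To see that it is also a left inverse, we need a corresponding path inside $\cB(M)$. It is a rotation.

\begin{lemma}\label{lem:rot}
Let $(g,h,\phi)\in\cB(M)$, let $\delta'=\min(S(g,\phi)+h^2-2|dh|)$, and let $0<\epsilon'\le\delta'/4$. For $0\le\theta<\pi/2$, let $f$ solve $H_\phi(f)=G$, where
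\[
G=h\sin\theta+\epsilon'f\cos\theta,\qquad\text{and set}\qquad F=h\cos\theta-\epsilon'f\sin\theta .
\]
Then
\begin{equation}\label{eq:rot}
S(\gamma,\phi+\log W)-2|dF|_\gamma\ge\tfrac12\delta'+G^2-h^2 .
\end{equation}
In particular, $\theta\mapsto(\gamma,F,\phi+\log W)$ is a path in $\cB(M)$ that starts at $(g,h,\phi)$.
\end{lemma}
\begin{proof}
Since $V(f)\ge0$ and $|df|_\gamma\le1$, Lemma~\ref{lem:stab} bounds the left side of \eqref{eq:rot} from below by
\[
S(g,\phi)+G^2-2\big(\sin\theta\,|V(h)|+\cos\theta\,|dh|_\gamma\big)-2\epsilon'.
\]
By \eqref{eq:split} the bracket is at most $|dh|_g$, which proves \eqref{eq:rot}. Finally $F^2+G^2\ge h^2$, and $f=0$ when $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. A right inverse.} Given $(g,K)\in\cD(M)$, choose $A$ and $\epsilon$ as in Theorem~\ref{thm:path}, with also $A^2\ge C_1$ and $2A\epsilon<\delta$. Let $e^{-\phi/2}$ be a first eigenfunction of $-4\Delta_\gamma+R_\gamma+C_1\eta^2$. By Proposition~\ref{prop:spectral}, $S(\gamma,\phi)+C_1\eta^2\ge\delta$, so $(\gamma,A\eta,\phi)\in\cB(M)$. Making the choices continuously, we obtain a map
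\[
\rho:\cD(M)\to\cB(M),\qquad\rho(g,K)=(\gamma,A\eta,\phi).
\]
Its homotopy class does not depend on the admissible choice of $A$, $\epsilon$ and $\phi$. Follow the path of Theorem~\ref{thm:path}, and then the segment from $\phi_*$ to $\phi$, which is allowed by Lemma~\ref{lem:conf}. This shows that $\iota\rho\simeq\mathrm{id}$.

\emph{Step 2. Removing the weight.} Let $\cB_0\subset\cB(M)$ be the subset where $\phi=0$. We claim that the identity of $\cB(M)$ is homotopic to a map into $\cB_0$. In Lemma~\ref{lem:rot} we have $h=F\cos\theta+G\sin\theta$, and so
\[
G^2\ge(h-F\cos\theta)^2\ge h^2-\tfrac12F^2-2h^2\cos^2\theta .
\]
Rotate until $2\cos^2\theta\max h^2\le\delta'/4$. By \eqref{eq:rot} the new triple satisfies $S+\frac12F^2-2|dF|>0$. Since $\kappa\ge\frac12$, the path in Lemma~\ref{lem:conf} then carries it into $\cB_0$ within $\cB(M)$.

\emph{Step 3. A left inverse.} By Step 2 it suffices to show that $\rho\iota|_{\cB_0}$ is homotopic to the inclusion. Let $(g,h,0)\in\cB_0$. Then $\iota(g,h,0)=(g,\frac h{n-1}g)$, and its Jang equation is
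\[
H(f)=\big(1+\tfrac{\Theta^2}{n-1}\big)h-2\Theta\eta,\qquad\eta=-\epsilon f.
\]
Take $A$ large and $A\epsilon$ small. Apply Lemma~\ref{lem:rot} with $\epsilon'=\epsilon\sqrt{1+A^2}$, up to the angle $\theta$ with $\tan\theta=A$. At that angle $G=h\sin\theta-\eta$ and $F=h\cos\theta+A\eta$. Next, for $s\in[0,1]$, solve $H(f)=G_s$, where
\begin{gather*}
G_s=k_sh-(1-s+2s\Theta)\eta,\qquad k_s=(1-s)\sin\theta+s\big(1+\tfrac{\Theta^2}{n-1}\big),\\
F_s=(1-s)h\cos\theta+A\eta .
\end{gather*}
We check that $(\gamma,F_s,\log W)\in\cB(M)$. Below, $C$ depends only on $n$, $\max|h|$ and $\max|dh|_g$. Proposition~\ref{prop:exist} gives $|\eta|\le C$.

Regard $G_s$ as a function of $h$, $f$ and $\Theta$. Its derivative in $f$ is positive, $V(f)\ge0$, and $V(\Theta)=v(\log\Theta)$. Also $k_s\beta\le(1+\frac12(1-\beta^2))\beta\le1$. Hence
\[
|d\log W|_\gamma^2+2V(G_s)\ge-2|dh|_g-\beta^2(\partial_\Theta G_s)^2 .
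\]
Since $\partial_\Theta G_s=\frac{2s\Theta}{n-1}h-2s\eta$ and $2s\beta^2\le n-1$,
\[
G_s^2-\beta^2(\partial_\Theta G_s)^2\ge\Big[\big(1+\tfrac{s\Theta^2}{n-1}\big)^2-\tfrac{4s^2\Theta^2\beta^2}{(n-1)^2}\Big]h^2-C|\eta|-\frac CA\ge h^2-C|\eta|-\frac CA .
\]
By Lemma~\ref{lem:stab} and $\cos\theta\le1/A$,
\[
S(\gamma,\log W)+F_s^2-2|dF_s|_\gamma\ge\delta'+\tfrac12A^2\eta^2-C|\eta|-\frac CA-2A\epsilon .
\]
This is positive for $A$ large and $A\epsilon$ small. At $s=1$ we have reached $(\gamma,A\eta,\log W)$, formed from the Jang graph of $\iota(g,h,0)$. This is an admissible choice of $\rho\iota(g,h,0)$. All steps are continuous in $(g,h)$, so $\rho\iota\simeq\mathrm{id}$.
\end{proof}

\section{Deformation classes in dimension four}\label{sec:four}

In this section $n=4$ and $M$ is oriented. For a complete metric, $\lambda_0$ denotes the bottom of the spectrum of $-4\Delta+R$. If a metric with cylindrical ends over $\Sigma$ has $\lambda_0>0$, then so does $\Sigma$, as one sees from slowly varying test functions far out on the ends.

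\subsection{Necks in the Jang graph}
Fix a compact family in $\cD(M)$, with constants $\delta,C_0,C_1$ that are valid for all of its members. Choose $r>0$ with $C_1r^2\le\delta/2$, and let $L=100/\sqrt\delta$. We call $\{|\eta|<r\}$ the \emph{band}. By Proposition~\ref{prop:spectral},
\begin{equation}\label{eq:band}
\int\big(4|d\psi|_\gamma^2+R_\gamma\psi^2\big)\ge\tfrac\delta2\int\psi^2\qquad\text{for }\psi\text{ supported in the band.}
\end{equation}

\begin{definition}
Let $I$ be an open interval with $\overline I\subset(-r,r)$. A \emph{cut at level $I$} is a compact smooth domain $\Omega\subset M$, possibly empty or equal to $M$, with the following properties.
\begin{enumerate}
\item $\{\eta\ge\sup I\}\subset\Omega\subset\{\eta>\inf I\}$.
\item $\Sigma=\partial\Omega$ has a collar $\Sigma\times[-L,L]\subset\{\eta\in I\}$, on which the second coordinate satisfies $|dz|_\gamma<2$.
\item The restriction of $\gamma$ to the collar extends to a metric on $\Sigma\times\R$ that has $\lambda_0>\delta/4$ and equals a product $\gamma_\Sigma+dz^2$ outside a compact set.
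\end{enumerate}
\end{definition}

A cut remains a cut when $(\gamma,\eta)$ is perturbed slightly.

\begin{lemma}\label{lem:neck}
Given $I$, for all small $\epsilon$ every member of the family has a cut at level $I$.
\end{lemma}
\begin{proof}
Suppose this fails for $\epsilon_i\to0$ and data $(g_i,K_i)\to(g,K)$. The condition $\eta_i\in I$ confines $f_i$ to an interval of length $|I|/\epsilon_i$. Divide it into about $\epsilon_i^{-1/2}$ equal parts. We find $t_i$ and $L_i\to\infty$ such that $\{|f_i-t_i|\le L_i\}$ lies in $\{\eta_i\in I\}$ and has $g_i$-volume tending to zero.

Let $E_i=\{z<f_i-t_i\}\subset M\times\R$. The unit normal of $\partial E_i$, extended by vertical translation, has divergence bounded by $C_0$. So the sets $E_i$ are uniformly almost minimizing for perimeter. In ambient dimension at most seven, a sequence of such sets has a subsequence that converges in $L^1_{\mathrm{loc}}$ to a set $E$ with $C^{1,\alpha}$ boundary, and the boundaries converge locally in $C^{1,\alpha}$ with multiplicity one; see \cite[Appendix A]{Ei} and \cite{AEM,Mag}. By \eqref{eq:jang}, the mean curvature of $\partial E_i$ is a function of position and normal whose derivatives are locally bounded, uniformly in $i$. Schauder estimates make the convergence smooth.

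The volume condition shows that the horizontal slices of $E$ all agree, so $\partial E=\Sigma\times\R$ for a closed hypersurface $\Sigma\subset M$, possibly empty. Hence for large $i$ the set $\{|f_i-t_i|\le L+1\}$ is parametrized by $\Sigma\times[-L-1,L+1]$, with $z=f_i-t_i$, and $\gamma_i\to\gamma_\Sigma+dz^2$ smoothly. The same holds with any length in place of $L+1$, so by \eqref{eq:band} the limit cylinder has $\lambda_0\ge\delta/2$. Interpolating between $\gamma_i$ and the product on $L\le|z|\le L+1$ shows that $\{f_i\le t_i\}$ is a cut for large $i$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:between}
Let $\Omega'\subset\Omega$ be cuts at two levels with disjoint closures. Then the interior of $Y=\overline{\Omega\setminus\Omega'}$ has a complete metric with cylindrical ends and $\lambda_0>0$.
\end{lemma}
\begin{proof}
Attach to $(Y,\gamma)$ the outer halves $\{z\ge0\}$ of the extended collars. Let $\chi_1$ be $1$ on $Y$, $\cos(\pi z/2L)$ for $0\le z\le L$, and $0$ beyond. Let $\chi_2=(1-\chi_1^2)^{1/2}$. Then \eqref{eq:band} applies to $\chi_1\psi$, and the bound $\lambda_0>\delta/4$ applies to $\chi_2\psi$. The localization error is $4(|d\chi_1|^2+|d\chi_2|^2)\le4\pi^2/L^2<\delta/8$.
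\end{proof}

\subsection{Monopoles on long necks}
For a compact domain $Y\subset M$, let $\mathcal H(Y)\subset H^2(M;\R)$ consist of the classes of closed forms supported in the interior of $Y$. Let $b^+(Y)$ be the largest dimension of a subspace of $\mathcal H(Y)$ on which the intersection form is positive definite. The next result is a variant of E.~Witten's vanishing theorems \cite{Wi}, proved by the usual stretching of necks.

\begin{proposition}\label{prop:SW}
Let $M$ be as in Theorem~\ref{thm:SW}, and let $Y\subset M$ be a compact domain with boundary $\Sigma$.
\begin{enumerate}
\item If $\Sigma$ has a metric with $\lambda_0>0$, then $H^2(M;\R)\to H^2(\Sigma;\R)$ is zero.
\item If the interior of $Y$ has a complete metric with cylindrical ends and $\lambda_0>0$, then $b^+(Y)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a spin$^c$ structure with first Chern class $c_1$ and a self-dual two-form $\xi$, the Seiberg--Witten equations are
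\[
D\Psi=0,\qquad F^+=\sigma(\Psi)+\xi,
\]
where $F$ is the real curvature form, representing $2\pi c_1$. With the usual normalization there is a universal constant $c_0$ such that $|\sigma(\Psi)|\le c_0|\Psi|^2$, and the Weitzenb\"ock formula \cite{Mo} gives
\begin{equation}\label{eq:weitz}
\tfrac12\Delta|\Psi|^2\ge\big|d|\Psi|\big|^2+\tfrac14\big(R+|\Psi|^2-c_0|\xi|\big)|\Psi|^2 .
\end{equation}
Under hypothesis (i) there is a spin$^c$ structure for which solutions exist for every metric and every $\xi$ \cite{Mo,BF}. By C.~Taubes \cite{Ta}, (ii) implies (i) when $b^+(M)\ge2$. We assume (i) for now and treat $b^+(M)=1$ at the end.

Let $M_T$ be $M$ with a metric that contains the product neck $\mathcal N_T=\Sigma\times[0,2T]$ and is independent of $T$ elsewhere. In case (2) we arrange that $Y\cup\mathcal N_T$ is a truncation of the given complete metric, with $Y$ attached at $z=0$. Assume $c_0|\xi|\le\lambda_0/2$. Constants $C$ below do not depend on $T$. The maximum principle gives $|\Psi|\le C$. Let $\chi$ be supported in $\mathcal N_T$ in case (1), or in $Y\cup\mathcal N_T$ in case (2). Multiplying \eqref{eq:weitz} by $\chi^2$ and integrating, we get
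\begin{equation}\label{eq:cutoff}
\tfrac18\lambda_0\int\chi^2|\Psi|^2\le\int|d\chi|^2|\Psi|^2 .
\end{equation}
A cutoff that falls to zero over unit length at the ends of the neck gives $\int_{M_T}|\Psi|^2\le C$. Since $\|F^+\|^2-\|F^-\|^2=4\pi^2c_1^2$, it follows that
\begin{equation}\label{eq:F}
\|F\|_{L^2(M_T)}\le C\big(1+\|\xi\|_{L^2}\big).
\end{equation}

\emph{Proof of (1).} Otherwise there is a closed two-form $\alpha$ on $M_T$, independent of $T$ off the neck, that equals on the neck a harmonic two-form $\zeta\ne0$ of $\Sigma$. Take $\xi=s\chi\zeta^+$, where $s$ is a small constant and $\chi$ is supported in the neck and equals $1$ for $1\le z\le2T-1$. We compute the three terms in
\[
\int_{\mathcal N_T}F\wedge\zeta+\int_{\mathcal N_T}F\wedge*\zeta=2\int_{\mathcal N_T}\langle F^+,\zeta^+\rangle .
\]
The number $\int_MF\wedge\alpha$ is topological, so the first term is $O(\sqrt T)$ by \eqref{eq:F}. We have $*\zeta=\pm dz\wedge*_\Sigma\zeta$ with $*_\Sigma\zeta$ closed, so the second term is $2Ta_0$, where $a_0$ depends only on $c_1$ and $\zeta$. The right side is $2Ts\|\zeta\|^2_{L^2(\Sigma)}+O(1)$. Letting $T\to\infty$ gives $s\|\zeta\|^2=a_0$ for every small $s$, which is absurd.

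\emph{Proof of (2).} Suppose $b^+(Y)>0$. On a manifold with cylindrical ends, the $L^2$ harmonic forms represent the image of compactly supported cohomology in ordinary cohomology, and they decay exponentially \cite[Proposition 4.9]{APS}. So there is a nonzero $L^2$ harmonic self-dual form $\omega$. On the ends it has an exponentially decaying primitive. Cutting off the primitive near $z=T$ gives closed forms $\omega_T$, supported in $Y\cup\{z\le T\}$ and uniformly bounded, with $\|\omega_T-\omega\|_{L^2}\to0$. Their class $e\in H^2(M;\R)$ does not depend on $T$, and $e^2>0$.

Let $a_0=2\pi c_1\cdot e$. Fix a small self-dual form $\xi$, supported in $Y$, with $\int\langle\xi,\omega\rangle\ne a_0$. In \eqref{eq:cutoff}, let $\chi$ fall linearly from $1$ to $0$ on $T\le z\le2T$. This shows that the integral of $|\Psi|^2$ over the support of $\omega_T$ is at most $C/T^2$. Together with \eqref{eq:F} and $\|\omega_T^-\|_{L^2}\to0$, we obtain
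\begin{equation}\label{eq:pair}
a_0=\int F\wedge\omega_T=\int\langle\sigma(\Psi)+\xi,\omega_T^+\rangle-\int\langle F^-,\omega_T^-\rangle\longrightarrow\int\langle\xi,\omega\rangle ,
\end{equation}
a contradiction.

\emph{The case $b^+(M)=1$.} Now $M$ is symplectic and is not rational or ruled. In (1), $\Sigma$ is conformal to positive scalar curvature, so $H_2(\Sigma;\R)$ is spanned by embedded spheres. They have self-intersection zero in $M$. A symplectic four-manifold containing such a sphere of infinite order in homology is rational or ruled \cite{Li}. This proves (1).

For (2), choose the sign of $\omega$ so that $e$ is \emph{forward}, that is, in the same component of the positive cone as the symplectic class. Write the canonical class as $\mathsf k=\mathsf k_0+\sum E_i$, where $\mathsf k_0$ comes from a minimal model and the $E_i$ are exceptional classes. By \cite{Liu}, $\mathsf k_0^2\ge0$, and $\mathsf k_0$ pairs nonnegatively with the symplectic class of the minimal model. Hence $\mathsf k_0\cdot e\ge0$ by the light cone lemma. Each reflection $E_i\mapsto-E_i$ is induced by a diffeomorphism that preserves the forward cone. Pulling back the symplectic form, we may assume $E_i\cdot e\ge0$ for all $i$.

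Take the canonical spin$^c$ structure, for which $c_1=-\mathsf k$ and $a_0\le0$, and choose $\xi$ with $\int\langle\xi,\omega\rangle>0$. By Taubes' theorem \cite{Ta,Liu}, solutions exist whenever
\begin{equation}\label{eq:chamber}
2\pi c_1\cdot[\hat\omega]-\int\langle\xi,\hat\omega\rangle<0
\end{equation}
for a forward self-dual harmonic form $\hat\omega$. Let $\hat\omega_T$ be the self-dual harmonic part of $\omega_T$ on $M_T$. An exact form has self-dual and anti-self-dual parts of equal norm, so $\|\omega_T^-\|\to0$ implies $\|\omega_T-\hat\omega_T\|\to0$. In particular $\hat\omega_T$ is forward for large $T$. By (1), $c_1$ has a representative that vanishes on the neck and is independent of $T$. So the left side of \eqref{eq:chamber} tends to $a_0-\int\langle\xi,\omega\rangle<0$. Thus solutions exist for large $T$, and \eqref{eq:pair} is again a contradiction.
\end{proof}

\subsection{The invariant}
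\begin{proof}[Proof of Theorem~\ref{thm:SW}]
Let $\Omega'\subset\Omega$ and $Y$ be as in Lemma~\ref{lem:between}. By Proposition~\ref{prop:SW}(1), every class in $H^2(M;\R)$ has a representative that vanishes near $\partial\Omega\cup\partial\Omega'$. So $H^2(M;\R)$ is the orthogonal sum of $\mathcal H(\Omega')$, $\mathcal H(Y)$ and $\mathcal H(\overline{M\setminus\Omega})$, and also of $\mathcal H(\Omega)$ and $\mathcal H(\overline{M\setminus\Omega})$. With Proposition~\ref{prop:SW}(2) this gives
\begin{equation}\label{eq:add}
b^+(\Omega)=b^+(\Omega')+b^+(Y)=b^+(\Omega'),\qquad b^+(\Omega)+b^+(\overline{M\setminus\Omega})=b^+(M).
\end{equation}

Fix two levels $I,I'$ with disjoint closures, and $\epsilon_1$ such that cuts exist at both levels throughout the family for $\epsilon\le\epsilon_1$. By \eqref{eq:add}, for a given data set and a given $\epsilon$, all of these cuts have the same value of $b^+$. Cuts persist under perturbation, so this value is locally constant in the data and in $\epsilon\in(0,\epsilon_1]$. Call it $\sfb(g,K)$.

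Comparing with a third level shows that $\sfb$ does not depend on $I$ and $I'$. It does not depend on the admissible constants either, because the proof of Lemma~\ref{lem:neck} produces, at levels near zero, domains that are cuts for two choices of constants at once. So $\sfb$ is well defined on $\cD(M)$ and constant along paths, hence locally constant. It extends to $\cD'(M)$ by Proposition~\ref{prop:kernel}.

If $\tr_gK>0$, then $\eta\ge\frac12\min\tr_gK$ by \eqref{eq:bounds}, so a cut at a level near zero is all of $M$, and $\sfb=b^+(M)$. If $\tr_gK\ge0$, the path $(g,K+tg)$, $t\ge0$, leaves $J$ unchanged, increases $\mu$, and reduces us to the previous case. The case $\tr_gK\le0$ is symmetric.
\end{proof}

\subsection{Vacuum data on connected sums}
The following lemma locates a summand on one side of the cut.

\begin{lemma}\label{lem:barrier}
Let $(X,g_0,K_0)$ be closed with $\tr K_0>0$, and let $p\in X$. For every small $\varrho>0$ there is $c>0$ with the following property. Suppose a closed initial data set $(M,g,K)$ contains $X\setminus B_{\varrho/2}(p)$, and $(g,K)$ is sufficiently $C^2$-close to $(g_0,K_0)$ there. Then $\eta\ge c$ on $X\setminus B_\varrho(p)$ for all small $\epsilon$.
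\end{lemma}
\begin{proof}
Let $d$ be the distance from $p$. Fix a cutoff $0\le\chi(d)\le1$ that equals $1$ near $p$ and on whose support $d\,\Delta d\ge2$ and $d\,|K_0|\le1$. Let $\psi=\chi\varrho/d$, and define $\bar f(d)$ on $X\setminus B_\varrho(p)$ by $\bar f'=-\psi/\sqrt{1-\psi^2}$. The graph of $\bar f$ is a smooth compact hypersurface, which is vertical along its boundary. For $(g_0,K_0)$ it satisfies
\[
H(\bar f)-\tr_{\bar\gamma}K_0\le-\psi'-\psi\Delta d+\psi^2|K_0|-\tr K_0\le C\varrho-\tr K_0 ,
\]
where $\bar\gamma$ is its induced metric and $C$ does not depend on $\varrho$. For small $\varrho$ and all nearby $(g,K)$, we therefore have $H(\bar f)-\tr_{\bar\gamma}K\le-4c<0$.

Since $\bar f$ falls with infinite slope away from the boundary, $f-\bar f$ takes its maximum over $X\setminus B_\varrho(p)$ in the interior. At that point $2\epsilon\Theta f\le-4c$ by \eqref{eq:jang}, and so $\epsilon f\le-2c$. Hence $\eta\ge2c-\epsilon\operatorname{osc}\bar f$ on $X\setminus B_\varrho(p)$.
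\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vacuum}]
By S.~Bauer \cite[Proposition 4.5]{Bau} and \cite{Ta}, $M$ has a nonzero Bauer--Furuta invariant, so $\sfb$ is defined. Each $X_i$ has a metric $g_i$ of constant negative scalar curvature. Let $t_i>0$ solve $R_{g_i}+12t_i^2=2\Lambda$. Then $(g_1,t_1g_1)$ and $(g_2,-t_2g_2)$ are vacuum data of constant mean curvature with $(\tr K)^2>\frac83\Lambda$.

By \cite[Theorems 1.2 and 1.3]{BCS}, such data can be perturbed among vacuum data so as to have no Killing initial data on any neighborhood of finitely many given points. By \cite[Theorem 1.1 and the discussion after it]{CIP}, the perturbed data can be glued at two of these points to vacuum data on $M$, with no change outside arbitrarily small balls. We keep one of the given points away from the balls, so that the result has no Killing initial data and lies in $\cD'(M)$.

Apply Lemma~\ref{lem:barrier} and its time reverse, after pushing the data slightly into $\cD(M)$ if $\Lambda=0$. A cut at a level near zero contains $X_1$ minus a ball and misses $X_2$ minus a ball. By \eqref{eq:add}, $\sfb=b^+(X_1)$, which is neither $0$ nor $b^+(M)$. The same is true for nearby vacuum data.

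Every spacelike Cauchy surface is a level set of a Cauchy temporal function \cite{BS}. Convex combinations of such functions join any two of these surfaces by a smooth family. The induced data stay in $\cD'(M)$, since Killing initial data correspond to Killing fields of the development. So $\sfb$ has the same value on all Cauchy surfaces, and Theorem~\ref{thm:SW} gives the last assertion.
\end{proof}

\section{Deforming along the Jang graph}\label{sec:path}

We now prove Proposition~\ref{prop:spectral} and Theorem~\ref{thm:path}, for all $n\ge3$. As in the work of H.~Bray and M.~Khuri \cite{BrK}, we view $(M,g)$ as the slice $t=f$ in the static spacetime $\gamma-dt^2$. The idea is to lower the speed of light in this spacetime from $1$ to $0$, so that the slice ends up at rest. A linear elliptic equation decides how fast this happens at each point. In this section all tensor operations refer to $\gamma$ unless indicated.

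\subsection{The constraint map in the static frame}
Let $u\le0$ be a function, and set
\[
\lambda=e^u,\quad y=\lambda^{-2},\quad\varsigma=1-\lambda^2,\quad w=1-\lambda^2\beta^2,\quad\omega=-\tfrac u{n-1},\quad U=\nabla u .
\]
In the spacetime $\mathbf g=e^{2\omega}(\gamma-\lambda^2dt^2)$, the slice $t=f$ has metric $g_u=e^{2\omega}\hat g$ with $\hat g=\gamma-\lambda^2df^2$. Let $K_u$ and $\pi_u$ be its second fundamental form and momentum. For a symmetric two-tensor $T$, let $z[u,T]$ be the initial data set with metric $g_u$ and momentum $\pi_u+\pi'$, where
\[
\pi'\,dV_{g_u}=e^{-2\omega}T\,dV_\gamma .
\]
Define
\[
L_\lambda(T)=\tfrac1{n-1}\tr T+\kappa\lambda^2T(v,v),\qquad
Q_\lambda(T)=\tfrac1w\Big(\hat g_{ik}\hat g_{jl}T^{ij}T^{kl}-\tfrac1{n-1}(\hat g_{ij}T^{ij})^2\Big).
\]
At a point, write $v=\beta e$ with $|e|=1$. Let $a_T=T(e,e)$, let $b_T$ be the part of $Te$ orthogonal to $e$, and let $\mathring T$ be the trace-free part of $T$ restricted to $e^\perp$. Since $\hat g(e,e)=w$, we have
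\begin{equation}\label{eq:Q}
Q_\lambda(T)=(2-\kappa w)a_T^2-2a_TL_\lambda(T)+2|b_T|^2+\tfrac1w|\mathring T|^2,\qquad L_\lambda(\gamma)=2-\kappa w .
\end{equation}

\begin{lemma}\label{lem:E}
For a vector $Z$, let $\tau=1-\langle v,Z\rangle$ and
\begin{align*}
\cE[u,T](Z)={}&\tfrac12R_\gamma+G_\gamma(v,Z)+(\Div T)(Z)+\Div(U-\lambda^2Tv)\\
&-\tfrac\kappa2\tau|U|^2+\langle Z,U\rangle\big(L_\lambda(T)-\kappa\langle v,U\rangle\big)-\tfrac12\tau\lambda^2Q_\lambda(T),
\end{align*}
where $G_\gamma$ is the Einstein tensor of $\gamma$. Then $z[u,T]$ satisfies
\[
\mu-|J|=e^{-2\omega}\min_{|Z|\le\lambda}\ \tau^{-1}\cE[u,T](Z).
\]
\end{lemma}
\begin{proof}
Write $\mathbf Y=\partial_t+Z=N\mathbf n+X$ along the slice. As $Z$ ranges over $|Z|\le\lambda$, $\mathbf Y$ ranges over all future causal directions. We have
\[
dV_{g_u}=e^{n\omega}w^{1/2}dV_\gamma,\qquad\mathbf n\,dV_{g_u}=(\lambda^{-2}\partial_t+v)\,dV_\gamma,\qquad N\,dV_{g_u}=e^{2\omega}\tau\,dV_\gamma .
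\]
So it suffices to show that $(\mu N+J(X))\,dV_{g_u}=\cE\,dV_\gamma$. The left side is a quadratic polynomial in $\pi'$, and we compute its three parts.

The constant part is $\mathbf G(\lambda^{-2}\partial_t+v,\partial_t+Z)\,dV_\gamma$. The formulas for a static metric give $\mathbf G(\partial_t,Z)=0$ and
\begin{align*}
\mathbf G(\partial_t,\partial_t)&=\lambda^2\big(\tfrac12R_\gamma+\Delta u-\tfrac\kappa2|U|^2\big),\\
\mathbf G(v,Z)&=G_\gamma(v,Z)-\kappa\langle v,U\rangle\langle Z,U\rangle+\tfrac\kappa2|U|^2\langle v,Z\rangle .
\end{align*}
These account for the terms of $\cE$ that do not contain $T$.

For the linear part, extend $Z$ to a vector field independent of $t$. Before multiplication by $dV_{g_u}$, this part is
\[
-N\langle K_u,\pi'\rangle+(\Div_{g_u}\pi')(X)=\Div_{g_u}\big(\pi'(X^\flat)\big)-\tfrac12\langle\pi',\mathcal L_{\mathbf Y}\mathbf g\rangle .
\]
On the slice, $X^\flat=e^{2\omega}(Z^\flat-\lambda^2df)$ and $\mathcal L_{\mathbf Y}\mathbf g=e^{2\omega}\big(2Z(\omega)\hat g+\mathcal L_Z\gamma-2\lambda^2Z(u)df^2\big)$. So the linear part is $(\Div T)(Z)-\Div(\lambda^2Tv)+\langle Z,U\rangle L_\lambda(T)$ times $dV_\gamma$.

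The quadratic part is $-\frac12N\big(|\pi'|_{g_u}^2-\frac1{n-1}(\tr_{g_u}\pi')^2\big)dV_{g_u}=-\frac12\tau\lambda^2Q_\lambda(T)\,dV_\gamma$.
\end{proof}

\subsection{The spectral inequality}
Now let $f$ solve \eqref{eq:jang}. For $u=0$ the slice has metric $g$ and second fundamental form $K_0=\Theta\nabla_g^2f$, whose $\gamma$-trace is $H(f)$. There is a unique $P$ with $z[0,P]=(g,K)$, and
\[
(K-K_0)_{ij}=W\big(g_{ik}g_{jl}P^{kl}-\tfrac1{n-1}g_{kl}P^{kl}g_{ij}\big).
\]
Taking the $\gamma$-trace gives $\tr_\gamma(K-K_0)=-\Theta L_1(P)$. So \eqref{eq:jang} says that $L_1(P)=-2\eta$. Set $P_0=P+\eta\gamma$, and let $a,b,\mathring P$ be the components of $P_0$. For any number $\vartheta$,
\begin{equation}\label{eq:L}
L_\lambda(P_0-\vartheta\eta\gamma)=-\kappa\Theta^2\eta-\kappa\varsigma\beta^2a-(2-\kappa w)\vartheta\eta .
\end{equation}
By \eqref{eq:Q},
\begin{equation}\label{eq:Q1}
Q_1(P)=2(a^2+|b|^2-\eta^2)-\kappa\Theta^2(a-\eta)^2+\Theta^{-2}|\mathring P|^2 .
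\end{equation}
By Lemma~\ref{lem:E}, the energy condition for $(g,K)$ reads
\begin{equation}\label{eq:dec}
\cE[0,P](Z)\ge\delta\tau\qquad\text{for }|Z|\le1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
We have $|P_0v|^2=\beta^2(a^2+|b|^2)$ and $(a-\eta)^2\le2a^2+2\eta^2$. So \eqref{eq:Q1} gives $\frac12Q_1(P)\ge|P_0v|^2-2\eta^2$. Take $Z=0$ in \eqref{eq:dec}. Since $\Div(Pv)=\Div(P_0v)-\eta\Delta f+\epsilon\beta^2$,
\[
\tfrac12R_\gamma\ge\Div(P_0v)+|P_0v|^2+\delta-C_0|\eta|-2\eta^2 .
\]
Multiply by $2\psi^2$ and integrate. Then use $\int(\Div q+|q|^2)\psi^2\ge-\int|d\psi|^2$, valid for any vector field $q$, and $2C_0|\eta|\le\delta+C_0^2\eta^2/\delta$.
\end{proof}

\subsection{The path}
The operator $\Delta+2P_0v\cdot\nabla$ has the constants as its principal eigenfunctions, with eigenvalue zero. By the Krein--Rutman theorem, the adjoint equation
\begin{equation}\label{eq:FP}
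\Div(\nabla m-2mP_0v)=0
\end{equation}
has a unique positive solution with $\int m=1$, and it depends continuously on the data. For $\sigma\in[0,\infty)$, define $u$ by $y=1+\sigma m$, and set $q=\varsigma P_0v$. Then $y(U+q)=-\frac\sigma2(\nabla m-2mP_0v)$, so \eqref{eq:FP} becomes
\begin{equation}\label{eq:flux}
\Div(U+q)=2\langle U,U+q\rangle .
\end{equation}

Fix a smooth function $\vartheta_1$ with $\vartheta_1(x)=x$ for $x\le\frac14$, $\vartheta_1(x)=\sqrt x$ for $x\ge4$, and $\frac12\le x\vartheta_1'/\vartheta_1\le1$. For $A\ge4$, let
\[
\vartheta=A^2\vartheta_1(y/A^2),\qquad\varrho=y\,\vartheta'(y)/\vartheta\in[\tfrac12,1],\qquad P_u=P_0-\vartheta\eta\gamma .
\]
The path is $\sigma\mapsto z[u,P_u]$. It starts at $(g,K)$.

\begin{proposition}\label{prop:est}
If $A$ is large and $A\epsilon$ is small, in terms of $n$, $\delta$ and $C_0$, then $\cE[u,P_u](Z)\ge\frac12\delta\tau$ for all $\sigma$ and all $|Z|\le\lambda$.
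\end{proposition}
\begin{proof}
Let $D=\cE[u,P_u](Z)-\cE[0,P](Z)$. By \eqref{eq:dec} it suffices to show that $D\ge-\frac12\delta\tau$. The curvature terms and $\Div P$ cancel in the difference. Using \eqref{eq:flux} and $\nabla\vartheta=-2\varrho\vartheta U$, we are left with
\begin{equation}\label{eq:D}
\begin{split}
D={}&2\langle U,U+q\rangle-\tfrac\kappa2\tau|U|^2+\langle Z,U\rangle\big(2\varrho\vartheta\eta+L_\lambda(P_u)-\kappa\langle v,U\rangle\big)\\
&+\tfrac\tau2\big(Q_1(P)-\lambda^2Q_\lambda(P_u)\big)-(\vartheta-1)Z(\eta)-\Div\big((1-\vartheta/y)\eta v\big).
\end{split}
\end{equation}
Note that $\tau\ge1-\lambda\ge\varsigma/2$. Put $\hat Z=Z/\lambda$.

\emph{Case 1: $y\le A^2/4$.} Here $\vartheta=y$, $\varrho=1$, and the last term of \eqref{eq:D} vanishes. Since $wy-\Theta^2=y-1=\varsigma y$, \eqref{eq:L} gives
\[
2y\eta+L_\lambda(P_u)=-\kappa\varsigma(\beta^2a-y\eta).
\]
Substituting into \eqref{eq:Q},
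\[
Q_\lambda(P_u)=2(a^2+|b|^2-y^2\eta^2)+\tfrac1w|\mathring P|^2+\kappa(a-y\eta)\big[2\varsigma(\beta^2a-y\eta)-w(a-y\eta)\big].
\]
With \eqref{eq:Q1} this yields
\[
Q_1(P)-\lambda^2Q_\lambda(P_u)=2\varsigma(a^2+|b|^2+y\eta^2)+\tfrac{\varsigma}{w\Theta^2}|\mathring P|^2-\kappa\varsigma\big[(1-\varsigma\beta^2)a^2-2a\eta+y\eta^2\big].
\]
The resulting expression for $D$ is affine in $\kappa$. Dropping the term in $\mathring P$, we obtain $D\ge(1-\kappa)D_0+\kappa D_1-(y-1)Z(\eta)$, where
\begin{align*}
D_0={}&2\langle U,U+q\rangle+\tau\varsigma(a^2+|b|^2+y\eta^2),\\
D_1={}&2\langle U,U+q\rangle-\langle Z,U\rangle\big(\langle v,U\rangle+\varsigma\beta^2a-\varsigma y\eta\big)\\
&+\tfrac\tau2\big[\varsigma(a+\eta)^2+2\varsigma|b|^2+\varsigma^2(\beta^2a^2+y\eta^2)-|U|^2\big].
\end{align*}
We have $2\langle U,U+q\rangle\ge-\frac12|q|^2\ge-\frac12\varsigma^2(a^2+|b|^2)$, so $D_0\ge0$.

For $D_1$, write $q=\alpha e+q^\perp$, so that $\alpha=\varsigma\beta a$ and $q^\perp=\varsigma\beta b$. Set $B=\lambda\beta$ and $\zeta=\varsigma\eta/\lambda$. Then $\alpha+B\zeta=\varsigma\beta(a+\eta)$. Since $\varsigma\beta^2\le w$,
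\[
\varsigma(a+\eta)^2\ge\tfrac1w(\alpha+B\zeta)^2,\qquad\varsigma|b|^2\ge\tfrac1w|q^\perp|^2,\qquad\varsigma^2(\beta^2a^2+y\eta^2)=\alpha^2+\zeta^2 .
\]
So $D_1$ is at least the quantity $\mathcal F$ of Lemma~\ref{lem:alg}, which is nonnegative. Therefore
\[
D\ge-(y-1)\lambda\epsilon=-\varsigma\epsilon/\lambda\ge-A\epsilon\,\tau .
\]

\emph{Case 2: $y\ge A^2/4$.} Here $\lambda\le2/A$, so $\tau\ge\frac12$, and $\tau$, $w$, $\varsigma$ are all $1+O(1/A)$. Let $\hat\eta=\lambda\vartheta\eta$. Then $\frac A2|\eta|\le|\hat\eta|\le A|\eta|$. Put $\mathcal M=|U|^2+a^2+|b|^2+\hat\eta^2$. From \eqref{eq:L}, \eqref{eq:Q} and \eqref{eq:Q1}, with implied constants depending only on $n$,
\begin{align*}
\lambda\big(2\varrho\vartheta\eta+L_\lambda(P_u)-\kappa\langle v,U\rangle\big)&=(2\varrho-2+\kappa)\hat\eta+O(\sqrt{\mathcal M}/A),\\
Q_1(P)-\lambda^2Q_\lambda(P_u)&\ge(2-\kappa\Theta^2)a^2+2|b|^2+(2-\kappa)\hat\eta^2-O(\mathcal M/A).
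\end{align*}
By \eqref{eq:bounds}, the last two terms of \eqref{eq:D} are together at most $A\epsilon+\epsilon+|\eta||U|+C_0|\eta|$ in absolute value. Also $|2\varrho-2+\kappa|\le\kappa$ and $2-\kappa\Theta^2\ge1+\beta^2$. Hence
\begin{align*}
D\ge{}&(2-\tfrac\kappa2)|U|^2-2\beta|U|\sqrt{a^2+|b|^2}+\tfrac{1+\beta^2}2(a^2+|b|^2)\\
&-\kappa|U||\hat\eta|+(1-\tfrac\kappa2)\hat\eta^2-\frac{C\mathcal M+2C_0\sqrt{\mathcal M}}A-2A\epsilon .
\end{align*}
Use $\kappa|U||\hat\eta|\le\frac\kappa2(|U|^2+\hat\eta^2)$ and $\beta\le(\frac{1+\beta^2}2)^{1/2}$. Since $2-\kappa>1$, the first five terms are at least $c\mathcal M$ with $c=c(n)>0$. For large $A$ we conclude that $D\ge-C\,C_0^2/A^2-2A\epsilon$.

In both cases $D\ge-\frac12\delta\tau$ once $A$ is large and $A\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Let $s=\sigma/(1+\sigma)\in[0,1)$ and $\hat y=(1-s)y=1-s+sm$. Rescale $z[u,P_u]$ by multiplying lengths by the constant $(1-s)^{1/(2(n-1))}$. By Lemma~\ref{lem:E} and Proposition~\ref{prop:est}, the rescaled data satisfy
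\begin{equation}\label{eq:margin}
\mu-|J|\ge\tfrac12\delta\,\hat y^{-1/(n-1)} .
\end{equation}
They are obtained from the slice $t=\sqrt{1-s}\,f$ in the spacetime $\hat y^{1/(n-1)}(\gamma-\hat y^{-1}dt^2)$ by adding to its momentum the tensor
\[
\hat y^{-3/(2(n-1))}w^{-1/2}\lambda P_u .
\]
For $s$ near $1$ we have $\lambda P_u=\lambda P_0-A\eta\gamma$, where $\lambda=\sqrt{(1-s)/\hat y}\to0$ smoothly. So the path extends continuously to $s=1$. There the slice is totally geodesic, the metric is $m^{1/(n-1)}\gamma$, and the momentum is $-A\eta\,m^{-3/(2(n-1))}\gamma^{-1}$. This is the data set $\iota(\gamma,A\eta,\phi_*)$ with $\phi_*=-\frac12\log m$. Inequality \eqref{eq:margin} passes to the limit, and every step depends continuously on $(g,K,A,\epsilon)$.
\end{proof}

\appendix
\section{Existence for the graph equation}\label{app:exist}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
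At a critical point of $f$ we have $\nu=\partial_z$ and $\Theta=1$. This gives the bound on $|f|$. The coefficient of $f$ is positive, so the maximum principle gives uniqueness and shows that the linearized operator is invertible. The implicit function theorem then gives continuous dependence.

For the gradient estimate, we differentiate the equation along $v$ and use \eqref{eq:jacobi} with $\phi=0$. As a vector tangent to the graph, $v=\partial_z-\Theta\nu$, so its horizontal part has length at most $\Theta$. The symmetry of the shape operator gives $\nabla_v\nu=\nabla^\gamma\Theta$. Also $v(f)\ge0$. Hence $v(H)\ge-C\Theta-C|d\Theta|_\gamma$, and so
\[
\Delta_\gamma\log\Theta\le C+C|d\log\Theta|_\gamma-|d\log\Theta|_\gamma^2 .
\]
At a minimum point of $\log\Theta+kf$ we have $\nabla^\gamma\log\Theta=-kv$. Since $\Delta_\gamma f=\Theta H$ is bounded, $0\le C+Ck-k^2\beta^2$ at that point. For a large constant $k$ this forces $\beta^2\le\frac12$ there. Hence $\Theta\ge2^{-1/2}e^{-k\operatorname{osc}f}$ everywhere.

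The equation is now uniformly elliptic. The H\"older estimate for the gradient \cite[Theorem 13.6]{GT} and Schauder theory bound all derivatives of $f$. These estimates are uniform when $\mathcal K$ is replaced by $t\mathcal K$ with $0\le t\le1$. Existence follows by the continuity method, starting from $f=0$.
\end{proof}

\section{An algebraic inequality}

\begin{lemma}\label{lem:alg}
In a Euclidean space, let $e$ be a unit vector, $0\le B<1$, $\hat v=Be$, and $|\hat Z|\le1$. Set $w=1-B^2$ and $\tau=1-\langle\hat v,\hat Z\rangle$. For all vectors $U$ and $q=\alpha e+q^\perp$ with $q^\perp\perp e$, and all $\zeta\in\R$,
\begin{align*}
\mathcal F:={}&2\langle U,U+q\rangle-\langle\hat Z,U\rangle\big(\langle\hat v,U\rangle+B\alpha-\zeta\big)\\
&+\frac\tau2\Big[\frac{(\alpha+B\zeta)^2+2|q^\perp|^2}w+\alpha^2+\zeta^2-|U|^2\Big]\ge0 .
\end{align*}
\end{lemma}
\begin{proof}
Since $\mathcal F$ is affine in $\hat Z$, we may assume $|\hat Z|=1$. Write $U=U_ee+U^\perp$, and let $p=\langle\hat v,U\rangle$, $z=\langle\hat Z,U\rangle$, $t=1-\tau$ and $x=\zeta+B\alpha$. From $(\alpha+B\zeta)^2=x^2+w(\alpha^2-\zeta^2)$ we get
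\[
\mathcal F=\big(2-\tfrac\tau2\big)|U|^2-pz+\Big[zx+\frac{\tau x^2}{2w}\Big]+\big[2\alpha(U_e-Bz)+\tau\alpha^2\big]+\Big[2\langle U^\perp,q^\perp\rangle+\frac{\tau|q^\perp|^2}w\Big].
\]
Minimize the three brackets over $x$, $\alpha$ and $q^\perp$. Using $U_e^2+w|U^\perp|^2=w|U|^2+p^2$, we find
\begin{align*}
2\tau\mathcal F&\ge(1-2t-t^2+2B^2)|U|^2+2(1+t)pz-2p^2-(1+B^2)z^2\\
&=\big[(B^2-t^2)|U|^2+2tpz-p^2-B^2z^2\big]+\big[(1-2t+B^2)|U|^2-(z-p)^2\big].
\end{align*}
The first bracket is the Gram determinant of $U,\hat Z,\hat v$. The second is the Gram determinant of $U,\hat Z-\hat v$. Both are nonnegative.
\end{proof}

\end{document}
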